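\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\title{\it Uniform relative Manin-Mumford for semi-abelian surfaces, with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Sb}{\overline S}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\pg}{\succcurlyeq}
\newcommand{\bq}{\mathbf q}
\newcommand{\bz}{\mathbf z}

\begin{document}
\maketitle

\noindent
{\it Abstract}.\,- Consider a section of degree $D$ of a family of extensions of elliptic curves by $\G_m$, over a complex curve. We prove that if it takes more than $D^\kappa$ torsion values, then it is a Ribet section or factors through a strict subgroup scheme. The constant $\kappa$ is absolute: no height or field of definition enters the bound. One cannot take $\kappa<2$. For the lifts of toric degree $d$ of a fixed elliptic section we obtain the bound $O(d\log d)$, which is best possible up to the logarithm. We give an application to polynomial Pell equations.

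\tableofcontents

\section{Introduction}

\subsection{The viewpoint of degrees: uniform relative Manin-Mumford}

Let $S$ be a smooth irreducible complex curve, with smooth completion $\Sb$ and function field $K$. Let $G/S$ be an extension of an elliptic scheme $E/S$ by $\G_m$, with class $q\in\hat E(S)\simeq E(S)$. Let $s$ be a section of $G/S$, with projection $p\in E(S)$. We study the set of {\it torsion parameters}
$$S^G_\infty=\{x\in S(\C): s(x)\hbox{ is a torsion point of }G_x\}.$$
For data defined over $\Qb$, Bertrand, Masser, Pillay and Zannier \cite{BMPZ} proved that this set is finite unless $s$ factors through a strict subgroup scheme or is a {\it Ribet section}. Ribet sections are defined in \cite[\S1.1]{BMPZ}. Up to non-zero multiples, they come from the trivialization of the Poincar\'e bundle along the graph of an antisymmetric isogeny of a constant CM elliptic curve.

\medskip\noindent
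{\bf Question 1}: {\it when $S^G_\infty$ is finite, is its size bounded in terms of the degree of $s$ alone? Is there a polynomial bound?}

\medskip
The closest earlier results are the following.

\smallskip
i) Qualitative statements now hold in all dimensions and over $\C$. They are due to Gao and Habegger \cite{GH} for abelian schemes, and to Nguyen-Dang \cite{ND} for semi-abelian schemes. The latter also treats points of small height when the abelian part is a product of elliptic schemes. These are non-density theorems, which do not bound the size of $S^G_\infty$.

ii) When $G$ is constant, a bound in terms of the degree follows from the uniform Mordell-Lang theorem of Han, Luo and Yu \cite{HLY}. Its growth with the degree is not specified.

iii) Jones and Schmidt \cite{JS} announced an effective version of \cite{BMPZ}, with additional uniformity in certain cases. For squares of elliptic schemes, Binyamini \cite{Bi} gave polynomial bounds, which involve the height and the field of definition as well as the degree.

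\medskip
To measure $s$, let $J$ be the degree of the $j$-invariant of $E$. For $r\in E(K)$, let $d_r$ be the N\'eron-Tate height of $r$ over $K$, relative to the divisor $(0)$. Each $x\in\Sb$ gives a N\'eron symbol $\lambda_x:G(K)\to\Q$, a homomorphism extending ${\rm ord}_x$ on $K^*$; a formula is given in \S2.1. The {\it toric degree} and the {\it degree} of $s$ are
$$d=\sum_{x\in\Sb}|\lambda_x(s)|,\qquad D=2+J+d_p+d_q+d .$$
For a section $(\delta,p)$ of $\G_m\times E$, we have $d=2\deg\delta$. In general, if $G$ and $s$ are given by rational functions of degree at most $n$, then $D=O(n)$.

\medskip\noindent
{\bf Main Theorem}. {\it There is an absolute constant $\kappa$ with the following property. Let $S/\C$, $G$ and $s$ be as above, and suppose that $S^G_\infty$ has more than $D^\kappa$ elements. Then $S^G_\infty$ is infinite, and

i) either $s$ is a Ribet section;

ii) or $s$ factors through a strict subgroup scheme of $G/S$.}

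\medskip
The bound is thus uniform in the base curve, the group scheme and the section. Over $\Qb$ we prove it for all points of sufficiently small height (Theorem 2). The proof does not use the finiteness theorem of \cite{BMPZ}.

\subsection{The viewpoint of exponents: how many torsion values?}

The examples of Appendix I show that $\kappa\geq2$. If only the toric part of $s$ varies, we can determine the order of growth up to a logarithm.

\begin{Theorem}
Let $G/S$ and $p\in E(S)$ be defined over $\Qb$. There is a constant $c(G,p)$ such that every rational section $s\in G(\C(S))$ above $p$, of toric degree $d$, has either infinitely many torsion parameters or at most
$$c(G,p)\,(d+2)\log(d+2).$$
\end{Theorem}

If $d_p>0$, no bound of the form $o(d)$ holds (Appendix I). For curves in $\G_m^2$ the true order is quadratic in the degree, by Beukers and Smyth \cite{BS}. This suggests:

\medskip\noindent
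{\bf Question 2}: {\it can $D^\kappa$ be replaced by $cD^2$ in the Main Theorem?}

\medskip
We do not settle this. The exponent given by our proof is large, and we have not computed it.

\subsection{Plan of the paper}

$\bullet$ In \S2 we reduce to non-degenerate sections over $\Qb$. In \S3 we attach to $s$ two arithmetic intersection numbers. The first, $A$, is the limit of the toric height of $s(x)$ along the torsion parameters of $p$. The second, $H$, controls the height of all the data.

\smallskip\noindent
$\bullet$ By the Hodge index theorem, many torsion parameters force $A$ to be small. In \S4 this proves Theorem 1.

\smallskip\noindent
$\bullet$ In the general case (\S5), $N$ torsion parameters give $A\leq D^c(1+H/N)$. Our Main Lemma states that $H\leq D^c(1+A)$, so $H$ is bounded when $N$ is large. The torsion parameters then lie on real curves of controlled size, which contradicts their equidistribution.

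\smallskip\noindent
$\bullet$ The Main Lemma is proved in \S6, by constructing test functions on the regions where $E$ is close to a cusp. The appendices contain the lower bounds and the application to Pell equations.

\medskip
Several ideas are borrowed. The adelic divisors of elliptic sections are those of DeMarco and Mavraki \cite{DM1,DM2}. Obtaining uniformity from opposite bounds for a height pairing is the method of DeMarco, Krieger and Ye \cite{DKY}. Points are smoothed as in Favre and Rivera-Letelier \cite{FRL}, and counted with the Hodge index theorem as in \cite{LSW}. The expression of the toric height through a maximum of two semipositive divisors also appears in \cite{ND}. Comparing measures on skeleta goes back to Gubler \cite{Gu}. Passing from a Liouville inequality to a polynomial bound for a zero set is in the spirit of \cite{Bi}, and the nearest-neighbour radii of \S4 are a familiar device in the study of Coulomb gases.

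\section{Restatement of the Main Theorem}

We write $U\ll V$ if $U\leq cV$, and $U\pl V$ if $U\leq D^cV$, where $c$ is an absolute constant. Since $D\geq2$, the first relation implies the second.

\subsection{Introducing coordinates}

A base change of degree $n$ multiplies $J,d_r,d$ by $n$. We may therefore assume that $E$ is pulled back from the universal curve over $Y(6)$. Then $J=0$ means that $E=E_0\times S$ is constant. The poles of $j$ on $\Sb$ are called {\it cusps}.

Fix once and for all an affine embedding of $Y(6)$, a section $r_6$ of order $6$, and a Weierstrass equation of the universal curve with invertible discriminant $\Delta$ (one exists already over $Y(3)$). Let $\omega$ be its invariant differential, and let $\wp(r),\wp'(r)$ be the coordinates of a point $r\neq0$.

Over a valued field, let $\nu$ be the N\'eron function, normalized as in \cite[Ch.~VI]{Si}. We set $\nu(0)=-\frac1{12}\log|\Delta|$. If the absolute value is archimedean, or if $|j|>1$, write $E=\G_m/\bq^\Z$, lift $r$ to $\bz_r\in\G_m$, and put
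$$\tau=-\log|\bq|,\qquad u_r=-\log|\bz_r|,\qquad b_r=u_r/\tau .$$
With $B_2(b)=b^2-b+\frac16$, we have for $r\neq0$
\begin{equation}\label{tate}
\nu(r)=\frac\tau2B_2(b_r)-\log\Big|(1-\bz_r)\prod_{n\geq1}(1-\bq^n\bz_r)(1-\bq^n/\bz_r)\Big| .
\end{equation}
In the remaining case, $r_6$ is integral on a model with good reduction, because $6$ is not a prime power. Hence
\begin{equation}\label{good}
\nu(r)=\frac1{12}\log^+\big|(\wp(r)-\wp(r_6))^6/\Delta\big| .
\end{equation}

The section $s$ is a non-zero element of the fibre at $(p,q)$ of the Poincar\'e bundle $\cal P$. This fibre is ${\cal N}_{p+q}\otimes{\cal N}_p^{-1}\otimes{\cal N}_q^{-1}\otimes{\cal N}_0$, with ${\cal N}={\cal O}_E(0)$. Trivialize ${\cal N}_r$ over $K$ by the section $1$ if $r\ne0$, and by the dual of $\omega$ if $r=0$. Then $s$ becomes an element $\delta\in K^*$, and minus the logarithm of its canonical norm is
\begin{equation}\label{lam}
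\lambda(s)=-\log|\delta|+\nu(p+q)-\nu(p)-\nu(q)+\nu(0).
\end{equation}
This is a homomorphism in $s$, so it vanishes on torsion points. For the absolute value $\exp(-{\rm ord}_x)$ of $K$ we get numbers $\nu_x(r)$ and $\lambda_x=\lambda_x(s)$, with $d_r=\sum_x\nu_x(r)$. They are integers away from the cusps, and lie in $\frac1{12m}\Z$ at a pole of $j$ of order $m$. In particular, at most $d+J$ of the $\lambda_x$ are non-zero.

For data over $\Qb$, we work over a number field $k$, enlarged when needed. The symbol $\sum_v$ denotes the sum over its places with weights $[k_v:\Q_v]/[k:\Q]$, so the infinite places have total weight $1$. We write $\lambda_v$ for the function $x\mapsto\lambda_v(s(x))$, and $h$ for the Weil height.

The {\it coordinates} of $s$ are the function $\delta$, the affine coordinates of $S\to Y(6)$, and the Weierstrass coordinates of $p$ and $q$ (when these are non-zero). For $r\neq0$, formulae (\ref{tate}) and (\ref{good}) bound $-\nu(r)$ above by $O(\log^+|j|)$, plus $O(1)$ at infinite places. So (\ref{lam}) and the usual comparison of naive and canonical heights give, for every coordinate $f$,
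\begin{equation}\label{coord}
\deg f\ll D,\qquad h(f(x))\ll1+h(j(x))+\hat h(p(x))+\hat h(q(x))+\sum_v|\lambda_v(x)| .
\end{equation}
The second bound holds for all but finitely many $x\in S(\Qb)$.

\begin{Lemma}\label{gap}
Each of $d,d_p,d_q$ is either $0$ or $\pg1$.
\end{Lemma}
\noindent{\it Proof}: this is clear for $d$, and also for $d_r$ if $J=0$. If $J>0$ and $r$ is not torsion, we use the Fourier averaging of Hindry and Silverman \cite{HS}. At a cusp $x$ of order $m$ we have $mb_r\in\Z$. The periodic function $B_2$ has the non-negative Fourier coefficients $1/(2\pi^2l^2)$, $l\neq0$. Keeping those with $m\mid l$ gives
$$\sum_{1\leq i\neq i'\leq n}\nu_x((i-i')r)\geq\frac{n^2}{12m}-\frac{nm}{12}.$$
At other points $\nu_x\geq0$. Summing over $x$ with $n=2J^2$ yields $n^4d_r\geq J^3/6$. \qed

\subsection{Degenerate sections}

We call $s$ {\it degenerate} in each of the following cases:

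\smallskip
- $d_p=0$;

- $d=d_q=0$;

- $d_p>0$, $d=J=0$, and $q^*\omega/p^*\omega$ is constant.

\begin{Proposition}\label{deg}
If $s$ is degenerate, then $S^G_\infty$ is empty or infinite. If it is infinite, then $s$ is a Ribet section or factors through a strict subgroup scheme.
\end{Proposition}
\noindent{\it Proof}: suppose $d_p=0$. Either $p$ is constant of infinite order, and $S^G_\infty$ is empty, or a non-zero multiple of $s$ is a section of $\G_m$, and the claim is clear. So let $d_p>0$ and $d=0$. Then $p$ has infinitely many torsion parameters (see \cite[Prop.~1(iv)]{BMPZ}, whose proof is analytic).

If $q$ has finite order $n$, there is a character $\chi:G\to\G_m$ inducing the $n$-th power on $\G_m$. The function $\chi(s)$ has divisor $\sum n\lambda_x\,x=0$, so it is constant. If it is not a root of unity, $S^G_\infty$ is empty. Otherwise $s$ factors through a strict subgroup scheme, and has the same torsion parameters as $p$.

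If $q$ is not torsion, then $J=0$ and $q^*\omega/p^*\omega$ is constant. The image of $(p,q)$ is a translate of an elliptic curve, so $nq=\alpha p+q_0$ with $n\geq1$, $\alpha\in{\rm End}(E_0)$ and $q_0\in E_0(\C)$. As $d=0$, the bundle $(p,q)^*{\cal P}$ is trivial on $\Sb$. Taking norms along $p$, we see that $({\rm id},\alpha)^*{\cal P}\otimes{\cal P}_{q_0}$ is torsion in ${\rm Pic}(E_0)$. Its degree $\alpha+\bar\alpha$ therefore vanishes. The first factor is then symmetric of degree $0$, hence torsion. So $q_0$ is torsion and $\alpha\neq0$.

After a base change, there is thus a Ribet section $s_R$ above $p$, with the same torsion parameters as $p$ \cite[\S2.3 and Thm.~3(i)]{BMPZ}. It has toric degree $0$, since a multiple of it comes from a trivialization over a complete curve. Hence $s-s_R$ is a constant in $\C^*$. If this is a root of unity, $s$ is a Ribet section and $S^G_\infty$ is infinite. Otherwise $S^G_\infty$ is empty. \qed

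\subsection{Small points and restatement}

For $x\in S(\Qb)$, put $\hat h(s(x))=\hat h(p(x))+\sum_v|\lambda_v(x)|$. This vanishes on $S^G_\infty$.

\begin{Theorem}
There is an absolute constant $\kappa$ such that, for every non-degenerate section $s$ over $\Qb$, at most $D^\kappa$ points $x\in S(\Qb)$ satisfy $\hat h(s(x))\leq\exp(-D^\kappa)$.
\end{Theorem}

Together with Proposition \ref{deg}, this implies the Main Theorem. Indeed, let $s$ be non-degenerate over $\C$, with $N$ distinct torsion parameters. Spread out the data, these $N$ points and the minimal regular model of $E$ over a finitely generated $\Qb$-algebra. At a general $\Qb$-point, the curve stays smooth and irreducible, and the $N$ points stay distinct torsion parameters. The numbers $\nu_x$, ${\rm ord}_x\delta$ and $J$ are unchanged, and a non-constant $q^*\omega/p^*\omega$ stays non-constant. So $D$ and non-degeneracy are preserved, and $N\leq D^\kappa$.

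From now on, $s$ is non-degenerate and defined over $\Qb$, and $K=\Qb(S)$. In proving Theorem 2 we may also assume that {\it $K$ is generated by the coordinates}. Indeed, $G$ and $s$ descend to the subfield they generate, whose index is $\ll D$ by (\ref{coord}).

\section{The overall strategy}

\subsection{Intersection numbers}

We use integrable adelic $\Q$-divisors on $\Sb$; see \cite{Zh}, and \cite[\S2]{DM2} for a summary. Such an $X$ consists of a divisor ${\rm div}X$ and Green functions $g_{X,v}$ on the Riemann surfaces or Berkovich curves $\Sb_v$. It has a height function $h_X$, and curvature measures $\mu_{X,v}=dd^cg_{X,v}+\delta_{{\rm div}X}$ of total mass $\deg X$. Here $dd^c\log|\zeta|=\delta_0$. It is semipositive when these measures are positive. We often drop the index $v$. The intersection pairing is symmetric, vanishes on principal divisors, and satisfies
\begin{equation}\label{int}
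X\cdot X'=h_X({\rm div}X')+\sum_v\int g_{X',v}\,d\mu_{X,v}.
\end{equation}
We rely on three known results.

\smallskip
(a) {\it Hodge index theorem} \cite[Cor.~7.1.2]{Mo}: if $\deg X=0$, then $X^2\leq0$.

(b) For $r\in E(K)$, the divisor $\sum\nu_x(r)\,x$ with Green functions $\nu_v(r)$ is a semipositive adelic divisor $L_r$ of degree $d_r$. It satisfies $L_r^2=0$, and $h_{L_r}(x)=\hat h(r(x))$ away from the cusps \cite[Thm.~1.1]{DM1}. (The cases where $E$ is constant or $r$ is torsion are classical.) By the quasi-parallelogram law, $r\mapsto L_r$ is quadratic modulo $\Q$-principal divisors.

(c) Put $L=L_p/d_p$, and fix a sequence $(x_n)$ of distinct torsion parameters of $p$. Since $h_L(x_n)=0=L^2$, we have $h_X(x_n)\to X\cdot L$ for every integrable $X$ \cite[Lemme~6.1]{CT}.

\smallskip
Apply (a) to $X-(\deg X)L$. This gives $\|X\|^2:=2(\deg X)\,X\cdot L-X^2\geq0$, and the Cauchy-Schwarz inequality
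\begin{equation}\label{CS}
\big|X\cdot X'-(\deg X)\,X'\cdot L-(\deg X')\,X\cdot L\big|\leq\|X\|\,\|X'\| .
\end{equation}

For $f\in K$, let $O_f$ be the polar divisor of $f$ with Green functions $\log^+|f|_v$. It is semipositive, and $O_f^2=0$. Next, put
$$P=\Big(\sum\lambda_x\,x,\ (\lambda_v)_v\Big),\qquad M=\Big(\sum|\lambda_x|\,x,\ (|\lambda_v|)_v\Big).$$
By (\ref{lam}), $P=X_1-X_2$, where $X_2=L_p+L_q$ and $X_1$ differs from $L_{p+q}$ by a $\Q$-principal divisor. A maximum of subharmonic functions is subharmonic, so $\max(X_1,X_2)$ is semipositive. Hence $M=2\max(X_1,X_2)-X_1-X_2$ is integrable, and $|\mu_M|$ has mass $\ll d+d_p+d_q$ at each place.

Write $\mu_r$ for $\mu_{L_r}$. Where (\ref{tate}) applies, $\tau$ and $u_r$ are locally harmonic, and
\begin{equation}\label{curv}
\mu_r=dd^c(u_r^2/2\tau),\qquad\mu_P=dd^c(u_pu_q/\tau).
\end{equation}
At an infinite place, $\mu_r$ thus has density $\tau|\nabla b_r|^2/2\pi$. Finally, we set
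$$A=M\cdot L,\qquad B=L_q\cdot L,\qquad H=1+A+O_j\cdot L .$$
The three intersection numbers appearing here are non-negative, by (c).

\begin{Lemma}\label{inter}
i) The height $h_{L_r}$ vanishes at the cusps. Consequently,
$$O_j\cdot L_r=\sum_v\int\log^+|j|_v\,d\mu_r,\qquad\sum_v\int|\lambda_v|\,d\mu_p\leq d_pA .$$
ii) We have $\|M\|^2=2dA+2d_pB$. Each of $B$, $\|M\|^2$, $\|L_q\|^2$ is $\pl A$.
\end{Lemma}
\noindent{\it Proof}: i) We may assume $r\neq0$. Let $t\in K$ be a local parameter at a cusp $x$. The Tate uniformization over $k((t))$ gives expansions
$$\bq=\alpha t^m+\cdots,\qquad\bz_r=\alpha't^{m'}+\cdots,\qquad1-\bz_r=\alpha''t^{m''}+\cdots,$$
with $\alpha,\alpha',\alpha''\in k^*$ and $0\leq m'<m$. They converge near $x$ at every place. Put $\beta=m'/m$. Then $u_r-\beta\tau$ has a finite limit at $x$, so $u_r^2/\tau=2\beta u_r-\beta^2\tau+o(1)$. By (\ref{tate}), the limit at $x$ of $\nu_v(r)+\nu_x(r)\log|t|_v$ is a linear combination of $\log|\alpha|_v$, $\log|\alpha'|_v$, $\log|\alpha''|_v$, with coefficients independent of $v$. The product formula gives $h_{L_r}(x)=0$. The rest follows from (\ref{int}).

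ii) Expanding $(m^2L_p+mnP+n^2L_q)^2=L_{mp+nq}^2=0$ gives $P^2=-2d_pB$. Put $M_\pm=(M\pm P)/2$. The Green function of $M_-$ vanishes on the open set where that of $M_+$ is positive, so $M_+\cdot M_-=0$ by (\ref{int}). Thus $M^2=P^2$, which gives the formula for $\|M\|^2$.

By (\ref{int}) and (i), the quadratic forms $(m,n)\mapsto M_\pm\cdot L_{mp+nq}$ are non-negative. Hence $|M_\pm\cdot P|^2\leq4(M_\pm\cdot L_p)(M_\pm\cdot L_q)$. Since $P^2=M_+\cdot P-M_-\cdot P$, we get
$$d_pB^2\leq A\;(M\cdot L_q).$$
On the other hand $\|L_q\|^2=2d_qB$, so (\ref{CS}) gives $M\cdot L_q\pl A+B$. By Lemma \ref{gap}, $B^2\pl A(A+B)$, whence $B\pl A$. \qed

\subsection{Discs around algebraic points}

Write $K=\Qb(t,t_1)$, with $t$ non-constant, and let $\Pi(t,t_1)=0$ be the irreducible relation. Let $\Sigma\subset\Qb$ be a finite non-empty set which contains the finite values of $t$ at the zeros and poles of the non-zero functions among
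\begin{equation}\label{list}
j,\qquad t_1,\qquad\frac{\partial\Pi}{\partial t_1}(t,t_1),\qquad\wp(r)-\wp(r_6)\quad(r\in\{p,q,p+q\},\ r\neq0).
\end{equation}
Call $x\in S(\Qb)$ {\it admissible} if $t(x)\notin\Sigma\cup\{\infty\}$. For such an $x$ and each $v$, we define an open disc $V_v(x)\subset\Sb_v$ around $x$, mapped isomorphically by $t$ onto $\{|t-t(x)|_v<\rho_v(x)\}$.

If $v$ is infinite, $\rho_v(x)$ is the distance from $t(x)$ to $\Sigma$; note that $t$ is unramified above this disc. If $v$ is finite, expand $\Pi$ at $(t(x),t_1(x))$, divide by the coefficient of $t_1-t_1(x)$, and let $C_v\geq1$ be the largest absolute value of a coefficient. By Hensel's lemma, the branch of $t_1$ through $x$ converges for $|t-t(x)|_v<C_v^{-2}$. We take for $\rho_v(x)$ the minimum of $C_v^{-2}$ and the distance from $t(x)$ to $\Sigma$. It equals $1$ for almost all $v$, and
\begin{equation}\label{rho}
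\sum_v|\log\rho_v(x)|\ll\sum_{\sigma\in\Sigma}h(t(x)-\sigma)+h(\Pi)+\deg\Pi\,\big(1+h(t(x))+h(t_1(x))\big).
\end{equation}
At infinite places we use the coordinate $\zeta=(t-t(x))/\rho_v(x)$ on $V_v(x)$.

\begin{Lemma}\label{disc}
i) If $v$ is finite, then $\mu_p$ vanishes on $V_v(x)$, and $\lambda_v+\log|\delta|_v$ is constant there.

ii) Let $v$ be infinite. After subtracting real multiples of $\tau$ from $u_p$ and $u_q$, we have on $|\zeta|\leq\frac23$
$$\tau\asymp\tau(x),\qquad|u_r|\ll(d_r\tau(x))^{1/2}\quad(r=p,q).$$
The function $\ell=\lambda_v-u_pu_q/\tau$ is harmonic off the support of ${\rm div}M$. The density of $\mu_p$ is $\ll d_p$ on $|\zeta|\leq\frac12$.

iii) If moreover $R\leq\frac12$ and $\{|\zeta|<R\}$ avoids the support of ${\rm div}M$, then the mean of $|\lambda_v|$ on $|\zeta|=R$ is
$$\ll|\lambda_v(x)|+R\,(d_pd_q)^{1/2}+|\mu_M|(\{|\zeta|<R\}).$$
\end{Lemma}
\noindent{\it Proof}: i) An invertible function on an open disc has constant absolute value. Apply this first to $j$ and $\Delta$, and then to the functions occurring in (\ref{tate}) or (\ref{good}). The four N\'eron functions in (\ref{lam}) are thus constant.

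ii) Harnack's inequality gives $\tau\asymp\tau(x)$ on $|\zeta|\leq\frac34$. Hence $\int|\nabla b_r|^2\ll d_r/\tau(x)$ on this disc. Subtract from $b_r$ its mean. Poincar\'e's inequality then bounds the $L^2$-norm of the harmonic function $u_r=\tau b_r$ by $O((d_r\tau(x))^{1/2})$. This bounds $u_r$ and its derivatives on smaller discs. The subtraction changes $u_pu_q/\tau$ only by a harmonic function, so (\ref{curv}) gives the assertion on $\ell$.

iii) By (ii), $\lambda_v$ is within $O(R(d_pd_q)^{1/2})$ of a harmonic function $\ell_1$ with $\ell_1(x)=\lambda_v(x)$. Let $m(R')$ be the mean of $|\ell_1|$ on $|\zeta|=R'$. Poisson's formula gives $m(R/5)\leq|\lambda_v(x)|+\frac12m(R)$. By Jensen's formula, the means of $|\lambda_v|$ on the circles of radii $R/5$ and $R$ differ by at most $\log5\cdot|\mu_M|(\{|\zeta|<R\})$. The two inequalities give the result. \qed

\medskip
Choose radii $R_v\leq\rho_v(x)$, almost all equal to $1$, with $R_v\leq\rho_v(x)/2$ at infinite places. Put
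$$g_{x,v}=\log^+\frac{R_v}{|t-t(x)|_v}\ \hbox{ on }V_v(x),\qquad g_{x,v}=0\ \hbox{ elsewhere}.$$
This turns the point $x$ into a semipositive adelic divisor $[x]$. Its curvature is the uniform measure on the boundary of the disc of radius $R_v$, which is a single point if $v$ is finite. By (\ref{int}),
\begin{equation}\label{xx}
[x]^2=\sum_v\log R_v,\qquad[x]\cdot[y]\geq\sum_vg_{x,v}(y)\geq0\quad(y\neq x).
\end{equation}
If the discs avoid the support of ${\rm div}M$, then $[x]\cdot M$ is the sum over $v$ of the boundary means of $|\lambda_v|$.

For $0<\varepsilon\leq\frac14$, we write $[x]_\varepsilon$ when $R_v=\rho_v(x)$ at finite places and $R_v=\varepsilon\rho_v(x)$ at infinite places. Lemma \ref{disc} gives
\begin{equation}\label{xL}
0\leq[x]_\varepsilon\cdot L\leq\hat h(p(x))/d_p+O(\varepsilon^2).
\end{equation}
The same bounds hold for smaller radii.

\subsection{What remains to be done}

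We shall apply (\ref{CS}) to $M$ and a sum of divisors $[x]$. The error comes from the terms $[x]^2$, which by (\ref{rho}) involve the height of the data. When $G$ and $p$ are fixed, this is harmless. In general we need the following inequality, proved in \S6.

\medskip\noindent
{\bf Main Lemma}. {\it If $s$ is non-degenerate and its coordinates generate $K$, then $H\pl1+A$.}

\section{A warm up: the lifts of a fixed section}

We prove Theorem 1. {\it In this section only, implied constants may depend on $G$ and $p$}, and $K$ need not be generated by the coordinates. By Proposition \ref{deg}, we may assume $d_p>0$. Specializing $\delta$ as in \S2.3, we may assume that $s$ is defined over $\Qb$. We may also take $d$ large, since bounded $d$ is covered by the Main Theorem, whose proof does not use this section. Lemma \ref{inter} gives $\|M\|^2\ll1+dA$.

\subsubsection*{A lower bound for $A$}

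For each of the finitely many conjugates of $(S,E,p)$, fix a square in a chart on which $\mu_p$ has a smooth positive density. Cut it into $n^2$ equal squares, with $2(d+J)\leq n^2\ll d$. At each infinite place, at least half of the open squares avoid the support of ${\rm div}M$. Put a rescaled copy of a fixed bump function on each of these.

This defines an adelic divisor $\Phi$ with ${\rm div}\Phi=0$, trivial at finite places. We have $\Phi\cdot L\gg1$ and $\|\Phi\|^2\ll d$. Also $|\mu_\Phi|\ll d\cdot\mu_p$, so $|\Phi\cdot M|\ll dA$ by (\ref{int}) and Lemma \ref{inter}(i). Now (\ref{CS}) gives $d\ll dA+(d(1+dA))^{1/2}$. As $d$ is large,
\begin{equation}\label{Alow}
A\gg1,\qquad\|M\|^2\ll dA .
\end{equation}

\subsubsection*{An upper bound for $A$}

Fix $t,t_1,\Sigma$ as in \S3.2, independently of $s$. Let $Z$ be a set of $N\geq d$ admissible torsion parameters, and put $\varepsilon=1/N$. The torsion parameters of $p$ have bounded height \cite[Prop.~1(ii)]{BMPZ}, so $-[x]_\varepsilon^2\ll\log N$ by (\ref{rho}). Let $X=\sum_{x\in Z}[x]_\varepsilon$. Then $X^2\leq2N\,X\cdot L\ll1$ by (\ref{xL}), and (\ref{xx}) gives
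\begin{equation}\label{pairs}
\sum_{x\neq y}\sum_vg_{x,v}(y)\ll N\log N .
\end{equation}

We now shrink the radii $R_v(x)$ twice. First, let $R'_v(x)$ be the minimum of $R_v(x)$ and the numbers $|t(y)-t(x)|_v$, for $y\neq x$ in $Z\cap V_v(x)$; at infinite places, divide this minimum by $4$. For each $v$, the open discs of radii $R'_v(x)$ are pairwise disjoint. By (\ref{pairs}),
$$\sum_x\sum_v\log(R_v(x)/R'_v(x))\ll N\log N .$$
Second, let $R''_v(x)\leq R'_v(x)$ be the largest radius for which the open disc avoids the support of ${\rm div}M$. Let $X',X''$ be the sums of the divisors $[x]$ for these two choices, and put
$$\Lambda=\sum_x\sum_v\log(R'_v(x)/R''_v(x)).$$

The discs being disjoint, we have $\|X'-X''\|^2=\Lambda$. Since $\lambda_v(x)=0$ on $Z$, Lemma \ref{disc} gives $0\leq X''\cdot M\ll N\varepsilon+d\ll d$. If $R''_v(x)<R'_v(x)$, some point of ${\rm div}M$, of multiplicity at least $1$, lies at distance $R''_v(x)$ from $x$. So $X'\cdot M\geq\Lambda$ by (\ref{int}). Applying (\ref{CS}) to $X'-X''$ and $M$, we find $\Lambda\ll d+\Lambda^{1/2}\|M\|$. Hence $\Lambda\ll dA$, and (\ref{xx}) gives
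$$\|X''\|^2\ll N\log N+dA .$$
Finally, (\ref{CS}) for $X''$ and $M$ yields
$$NA\ll d+\big((N\log N+dA)\,dA\big)^{1/2}.$$
Dividing by $A$ and using (\ref{Alow}), we get $N\ll d+(dN\log N)^{1/2}$. Therefore $N\ll d\log d$, and Theorem 1 is proved.

\section{The general case}

We now deduce Theorem 2 from the Main Lemma. The implied constants do not depend on $\kappa$, which is chosen last.

\subsection{Moderate functions}

Call $f\in K$ {\it moderate} if $\deg f\pl1$ and $O_f\cdot L=\lim h(f(x_n))\pl H$. We only apply this term to a bounded list of functions. By (\ref{coord}) and Lemma \ref{inter}(ii), the coordinates are moderate. So are sums, products and quotients of moderate functions.

Let $t$ be a non-constant coordinate, and write $'=d/dt$. For a moderate $f$, the irreducible relation $\Pi_f(t,f)=0$ has degree $\pl1$. Among polynomials of that degree, $\Pi_f$ is determined up to a scalar by its vanishing at the points $(t(x_n),f(x_n))$ with $n$ large. Cramer's rule gives $h(\Pi_f)\pl H$. It follows that:

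\smallskip
- $f'$ is moderate;

- $h(f(x))\pl H+h(t(x))$ whenever $t(x)$ and $f(x)$ are finite;

- if $f\neq0$, the finite values of $t$ at the zeros and poles of $f$ have height $\pl H$.

\smallskip\noindent
Take for $t_1$ a linear combination of the coordinates, with integer coefficients of size $\pl1$, which generates $K$ over $\Qb(t)$. Then the functions (\ref{list}) are moderate, and the genus $g$ of $\Sb$ is $\pl1$.

\subsection{The role of non-degeneracy}

We construct a {\it non-zero moderate function $f_0$} which, at each infinite place, is obtained by differentiating $\lambda_v$. Locally, let $\omega_1,\omega_2$ be a basis of periods of $\omega$, and put $\xi=\omega_2/\omega_1$ and $z_r=\log_E(r)/\omega_1$. Then $\tau=2\pi\,{\rm Im}\,\xi$ and $u_r=2\pi\,{\rm Im}\,z_r$.

Suppose first that $J=0$. Put $a=p^*\omega/dt$ and $w=q^*\omega/p^*\omega$; both are moderate. Let $\partial=a^{-1}\partial_t$ be the derivation with respect to $z=\log_E(p)$.

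\medskip\noindent
{\bf Case 1: $J=0$ and $w$ is not constant.} By (\ref{curv}), $\partial\bar\partial(\tau\lambda_v)=2\pi^2|\omega_1|^{-2}\,{\rm Re}\,w$. We take
$$f_0=\partial w=\pi^{-2}|\omega_1|^2\,\partial^2\bar\partial(\tau\lambda_v).$$

\noindent
{\bf Case 2: $J=0$ and $w$ is constant.} Then $d>0$. The N\'eron function is $-\log|\sigma|$ plus a real quadratic polynomial, where $\sigma$ is the Weierstrass function. So we can take
$$f_0=2\partial^3\lambda_v=(1+w)^3\wp'(p+q)-\wp'(p)-w^3\wp'(q)-\partial^3\log\delta,$$
omitting the term of a zero section. Near a point $y$ with $\lambda_y\neq0$, where $p$ has ramification index $m$, we have $f_0\sim-2m^{-1}\lambda_y\,(z-z(y))^{-3}$. Hence $f_0\neq0$.

\medskip
Suppose now that $J>0$, and put
$$a=\frac{\omega_1^2\,\xi'}{2\pi i},\qquad{\mathfrak m}_r=\omega_1\,\xi'^2\,\frac{d^2z_r}{d\xi^2}.$$
Here $a\neq0$ is the normalized Wronskian of the Picard-Fuchs equation, and ${\mathfrak m}_r$ is the image of $\log_E(r)$ under the monic Picard-Fuchs operator. By \cite{Ma}, $a$, ${\mathfrak m}_p$ and ${\mathfrak m}_q$ are given by universal rational expressions in the coordinates and their derivatives, and ${\mathfrak m}_r=0$ if and only if $r$ is torsion. So they are moderate, as is $w={\mathfrak m}_q/{\mathfrak m}_p$. The operator $\partial_\xi^2\bar\partial_\xi^2$ kills the product of $\tau$ by any harmonic function. Therefore
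\begin{equation}\label{four}
\partial_\xi^2\bar\partial_\xi^2(\tau\lambda_v)=\partial_\xi^2\bar\partial_\xi^2(u_pu_q)=2\pi^2\Big|\frac{d^2z_p}{d\xi^2}\Big|^2\,{\rm Re}\,w .
\end{equation}

\noindent
{\bf Case 3: $J>0$ and $q$ is not torsion.} If $w$ is not constant, take $f_0=w'=2\partial_t{\rm Re}\,w$.

If $w$ is constant, then $\log_E(q)-w\log_E(p)$ is a $\C$-linear combination of periods. The monodromy of the two logarithms defines classes $[p],[q]\in H^1(\pi_1(S),\Q^2)$, which thus satisfy $[q]=w[p]$ over $\C$. We have $[p]\neq0$: otherwise a non-zero multiple of $p$ would have a single-valued logarithm, and so be infinitely divisible, against the Lang-N\'eron theorem. Hence $w\in\Q^*$, and we take $f_0=w={\rm Re}\,w$.

\medskip\noindent
{\bf Case 4: $J>0$ and $q$ has finite order $n$.} Then $d>0$, and $n\ll J$ because $j$ factors through $X_1(n)$. With $\chi$ as in \S2.2, the function $f=\chi(s)$ satisfies $n\lambda_v=-\log|f|_v$. It has degree $nd/2$ and $O_f\cdot L=nA/2$, so it is moderate and non-constant. We take $f_0=f'/f=-2n\,\partial_t\lambda_v$.

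\medskip
Let $\Sigma$ consist of $0$ and the finite values of $t$ at the zeros and poles of the non-zero functions in (\ref{list}), of $\delta$, $a$, $f_0$, and of ${\mathfrak m}_p$ if $J>0$. It has $\pl1$ elements, each of height $\pl H$. The number of non-admissible points is $\pl1$, and the discs $V_v(x)$ avoid the support of ${\rm div}M$.

\subsection{Bounding the height}

Put $\theta=\exp(-D^\kappa)$. If Theorem 2 fails for $s$ and a large $\kappa$, there is a finite set $Z$ of $N\geq D^\kappa/2$ admissible points with $\hat h(s(x))\leq\theta$. We first show that
\begin{equation}\label{Hb}
H\pl1,\qquad\hbox{and}\qquad h(t(x))\pl1,\quad\sum_v|\log\rho_v(x)|\pl1\quad(x\in Z).
\end{equation}

Take $\varepsilon=\frac14$ and $x\in Z$. By (\ref{rho}), $\sum_v|\log\rho_v(x)|\pl H+h(t(x))$. By (\ref{xx}) and (\ref{xL}), the same bound holds for $\|[x]_\varepsilon\|^2$. Also $\|O_t\|^2\pl H$. So (\ref{int}) and (\ref{CS}) give
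$$h(t(x))\leq[x]_\varepsilon\cdot O_t\pl H+\big(H(H+h(t(x)))\big)^{1/2},$$
that is, $h(t(x))\pl H$.

Now let $Y=\frac1N\sum_{x\in Z}[x]_\varepsilon$. By (\ref{xx}) and (\ref{xL}), $\|Y\|^2\pl1+H/N$. By Lemma \ref{disc}, $Y\cdot M\pl1$. Then (\ref{CS}) and Lemma \ref{inter}(ii) give
$$A\leq Y\cdot M+\|Y\|\,\|M\|\pl1+\big((1+H/N)A\big)^{1/2}.$$
Thus $A\pl1+H/N$. By the Main Lemma, $H\pl1+H/N$. For $\kappa$ large, this proves (\ref{Hb}).

\subsection{The small values of $\lambda_v$}

\begin{Lemma}\label{cover}
Fix $c_1>0$. There are $0<c_2\leq\frac14$ and $c_3>0$ with the following property. Let $n\geq1$, and let $F$ be holomorphic on the ball of radius $c_1$ in $\C^2$, real on $\R^2$, with $|F|\leq e^n$. Suppose that some derivative of $F$ of order $\leq5$ has absolute value $\geq e^{-n}$ at $0$. Then, for $0<\varepsilon\leq\frac14$, the set
$$\{\zeta\in\R^2:\ |\zeta|\leq c_2,\ |F(\zeta)|\leq\varepsilon^{c_3n}\}$$
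is covered by $O(n^2\varepsilon^{-3/2})$ squares of side $\varepsilon/4$.
\end{Lemma}
\noindent{\it Proof}: take $c_2$ small compared with $c_1$; we may assume $\varepsilon<c_2$. On the real disc of small radius $R$, the Taylor polynomial of degree $5$ has maximum $\gg R^5e^{-n}$, and the remainder is $\ll R^6e^n$. Taking for $R$ a small multiple of $e^{-2n}$, we find a real point $\zeta_0$ with $|\zeta_0|\leq c_2$ and $|F(\zeta_0)|\geq e^{-O(n)}$.

Apply Cartan's minimum modulus estimate \cite[\S11.3]{Le} on each real line through $\zeta_0$. It gives $|F|\geq\varepsilon^{O(n)}$ on the part of the line in $|\zeta|\leq2c_2$, outside a set of length $\varepsilon$. So if $c_3$ is large and $\theta_1=\varepsilon^{c_3n}$, the set $\{|\zeta|\leq2c_2,\ |F|\leq3\theta_1\}$ has area $O(\varepsilon)$ and omits $\zeta_0$.

Let $Q$ be a Taylor polynomial of $F$, of degree $m\ll n\log(1/\varepsilon)$, with $|F-Q|\leq\theta_1$ on $|\zeta|\leq2c_2$. Take a generic grid of mesh $\varepsilon/4$. A square meeting our set either lies in $\{|Q|\leq2\theta_1\}$, or meets the curve $Q^2=4\theta_1^2$. By the area bound, there are $O(1/\varepsilon)$ squares of the first kind. The curve has $O(m^2)$ connected components and meets each grid line at most $2m$ times. So there are $O(m^2+m/\varepsilon)$ squares of the second kind. \qed

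\medskip
Consider the functions $j$, $\Delta^{\pm1}$, $a^{\pm1}$, $f_0^{-1}$, and ${\mathfrak m}_p^{\pm1}$ if $J>0$, together with their first five derivatives. By (\ref{Hb}), their values at $x\in Z$ have height $\pl1$. Call an infinite place $v$ {\it good} for $x$ if these values have absolute value at most $e^{n_1}$, if $|\log\rho_v(x)|\leq n_1$, and if $|\lambda_v(x)|\leq4\theta$. We can choose $n_1\pl1$ such that, for each $x\in Z$, the good places have total weight at least $\frac12$.

\begin{Lemma}\label{apply}
Let $v$ be good for $x$, and choose the periods so that $\xi(x)$ lies in the standard fundamental domain. Then $F=\tau\lambda_v/\tau(x)$, as a function of $\zeta$, satisfies the hypotheses of Lemma \ref{cover}, with $c_1$ absolute and $n\pl1$.
\end{Lemma}
\noindent{\it Proof}: we have $F=(\tau\ell+u_pu_q)/\tau(x)$. By Lemma \ref{disc}(ii), and (iii) with $R=\frac12$, the harmonic functions $\tau/\tau(x)$, $\ell$ and $u_r/\tau(x)^{1/2}$ have size $\pl1$ on $|\zeta|\leq\frac14$. So $F$ extends to a complex ball of absolute radius, where $|F|\pl1$.

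Next, $\tau(x)\ll n_1$. The relations
$$\omega_1^{12}\Delta=(2\pi)^{12}\,\bq\prod_{n\geq1}(1-\bq^n)^{24},\qquad\xi'=2\pi i\,a/\omega_1^2,\qquad\bq=e^{2\pi i\xi},$$
bound $\omega_1^{\pm1}$ and its first five derivatives at $x$ by $e^{O(n_1)}$. In each of the four cases, using (\ref{four}) in the third, $f_0(x)$ is therefore a linear combination of the derivatives of $F$ of order $\leq5$ at $\zeta=0$, with coefficients of size $\pl e^{O(n_1)}$. Since $|f_0(x)|_v\geq e^{-n_1}$, one of these derivatives is at least $e^{-n}$ in absolute value, with $n\pl1$. \qed

\subsection{End of the proof of Theorem 2}

Let $\varepsilon=D^{-c}$, with $c$ absolute and large. Then take $\kappa$ so large that $\theta$ is smaller than a suitable absolute multiple of $\varepsilon^{c_3n}$.

For an infinite place $v$, let $Z_v$ be the set of $x\in Z$ for which $v$ is good. It is covered by $\pl1$ discs $\{|\zeta|\leq c_2\}\subset V_v(x)$ with $x\in Z_v$. To see this, sort the values $t(x)$ by the nearest point of $\Sigma$ and by the dyadic size of $\rho_v(x)\in[e^{-n_1},e^{n_1}]$. Cut each of the $\pl1$ resulting annuli into $O(1)$ small pieces. Above each piece, $t$ is a trivial covering of degree $\pl1$.

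In each of these discs, $|F|\ll\theta$ on $Z_v$. By Lemmas \ref{cover} and \ref{apply}, $Z_v$ splits into at most $n_2\pl\varepsilon^{-3/2}$ classes, each contained in a square of side $\varepsilon/4$. Two distinct points $y,y'$ of a class satisfy $y'\in V_v(y)$ and $|t(y')-t(y)|\leq\varepsilon\rho_v(y)/2$. Hence $g_{y,v}(y')\geq\log2$. There are at least $|Z_v|^2/n_2-N$ such ordered pairs. Moreover $\sum_{v|\infty}|Z_v|\geq N/2$, so $\sum_{v|\infty}|Z_v|^2\geq N^2/4$.

Let again $Y=\frac1N\sum_{x\in Z}[x]_\varepsilon$. By (\ref{xx}) and (\ref{Hb}),
$$Y^2\geq\frac{\log2}{4n_2}-\frac{D^{O(1)}+\log(1/\varepsilon)}N .$$
But $Y^2\leq2\,Y\cdot L\pl\varepsilon^2+\theta$, by (\ref{xL}). Therefore
$$\varepsilon^{3/2}\pl\varepsilon^2+\theta+N^{-1}\log(1/\varepsilon),$$
with an implied exponent independent of $c$ and $\kappa$. This is false if $c$, and then $\kappa$, are large enough. Theorem 2 follows.

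\section{Proof of the Main Lemma}

At a finite place, put $\tau=\log^+|j|_v$. At an infinite place, put $\tau=2\pi\,{\rm Im}\,\xi$ with $\xi$ in the standard fundamental domain, so that $\tau=\log^+|j|_v+O(1)$. Set
$$m_{r,v}=\int\tau\,d\mu_{r,v},\qquad m_r=\sum_vm_{r,v}.$$
By Lemma \ref{inter}(i), $m_r=O_j\cdot L_r+O(d_r)$. Using (\ref{CS}) and Lemma \ref{inter}(ii) to bound $O_j\cdot L_q$, we get
\begin{equation}\label{mass}
H\pl1+A+m_p,\qquad m_p+m_q\pl H .
\end{equation}
So we must bound $m_p$.

The {\it Tate region} is $\{0<\tau<\infty\}$ at finite places, and $\{2\pi<\tau<\infty\}$ at infinite ones. Because of the level structure, $E$ is pulled back from the Tate curve on each of its components. Thus $b_r$ is well defined there modulo $1$. We write $b=b_p$.

As in the proof of Lemma \ref{inter}, $b$ tends at each cusp to a rational number with denominator at most $J$. These {\it cusp values} cut $\R/\Z$ into arcs of length at least $D^{-2}$. (If $J=0$, the only arc is the whole circle.)

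\subsubsection*{Annuli and fluxes}

Let $C$ be an annulus in the Tate region, fibred by $b$ over an interval $I$. At an infinite place, this means that $b$ is a fibration in circles. The form
$$\vartheta_r=\tau\,d^cu_r-u_r\,d^c\tau=\tau^2\,d^cb_r$$
is closed, and the {\it flux} $k_r(C)$ is its integral over any circle $b=\beta$, oriented as the boundary of $\{b<\beta\}$.

At a finite place, we mean that $b$ maps the skeleton of $C$ bijectively onto $I$. Orient the skeleton so that $b$ increases, and denote by a dot the derivative in arc length. The functions $\tau$ and $u_r$ are affine, so $k_r(C)=\tau\dot u_r-u_r\dot\tau=\tau^2\dot b_r$ is constant.

In both cases $k_p(C)>0$. For a smooth function $F$ on $I$, formula (\ref{curv}) and the harmonicity of $\tau$ and $\tau b_r$ give
\begin{equation}\label{flux}
\begin{gathered}
dd^c(\tau F(b))=F''(b)\,\mu_p,\\
\int_C\tau F(b)\,d\mu_p=k_p(C)\int_IF,\qquad\int_C\tau F(b)\,d\mu_P=2k_q(C)\int_IF .
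\end{gathered}
\end{equation}
At infinite places, for instance, the last two formulae come from $\tau\mu_p=db\wedge\vartheta_p$ and $\tau\mu_P=2\,db\wedge\vartheta_q$.

\begin{Proposition}\label{annuli}
There are $\eta\pg1$ and $T_0\pl1$ with the following property. For every $T\geq T_0$ and every place $v$, there are an interval $I_v$ of length $\eta$ and a finite set ${\cal C}_v$ of disjoint annuli, fibred by $b$ over $I_v$ and avoiding the support of ${\rm div}M$, such that:

i) if $v$ is finite, $m_{p,v}\leq\sum_{C\in{\cal C}_v}k_p(C)$;

ii) if $v$ is infinite, $\tau\geq T$ on the annuli, and $m_{p,v}-\sum_{C\in{\cal C}_v}k_p(C)\pl T$.

\noindent
The set ${\cal C}_v$ is empty for almost all $v$.
\end{Proposition}
\noindent{\it Proof}: i) If $m_{p,v}=0$, as happens for almost all $v$, no annulus is needed. Otherwise, mark on $\Sb$ the zeros and poles of $j$, the support of ${\rm div}M$, and three further points. Since $g\pl1$, the minimal skeleton of this marked curve has $\pl1$ vertices and edges, counting the infinite edges which lead to marked points \cite{BPR}. Off the skeleton, $\tau$ and $b$ are locally constant.

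On the part of an edge where $\tau>0$, the quantity $k=\tau^2\dot b$ is constant, and $\mu_p$ has density $k^2/\tau^3$. If $\tau$ tends to $0$ at an end, then $k=0$, because $\mu_p$ has finite mass. We also have $k=0$ on an edge leading to a marked point which is not a cusp. At a vertex in the Tate region, the outgoing slopes of $\tau$ sum to zero, and so do those of $u_p$. Hence the outgoing values of $k$ sum to zero, and $\mu_p$ has no atom there.

The image of the measure $\tau\mu_p$ under $b$ therefore has density $k(\beta)=\sum|k|$, summed over the points of the skeleton where $b=\beta$. By the balance at the vertices, this step function can only jump at cusp values. Its integral over $\R/\Z$ is $m_{p,v}$, so it is at least $m_{p,v}$ on one of the arcs. Inside this arc, choose $I_v$ of length $\pg1$ avoiding the values of $b$ at the vertices and on the edges with $k=0$. The segments of the skeleton above $I_v$ define the annuli.

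\smallskip
ii) Suppose $J>0$. Each level set of $\tau$ in the Tate region carries the flux $\int d^c\tau=J$. So on $\{T\leq\tau\leq2T\}$ we have $\int|\nabla\tau|^2\ll JT$, while $\int|\nabla b|^2\ll d_p/T$. By the coarea formula, there is a regular value $T'\in[T,2T]$ of $\tau$ with
\begin{equation}\label{short}
\int_{\tau=T'}|\nabla b|\ll(Jd_p)^{1/2}/T .
\end{equation}
Put $\Omega=\{T'\leq\tau<\infty\}$. Both $\partial\Omega$ and $\{\tau\leq T'\}$ are inverse images under $j$ of connected sets, so they have at most $J$ components. If $T_0$ is large, $b(\partial\Omega)$ is a union of at most $J$ arcs, of total length at most $\frac12D^{-2}$.

If $J=0$, then $\tau$ is constant. No annulus is needed when $\tau<T$, and otherwise we take $\Omega=\Sb_v$.

The image under $b$ of the restriction of $\tau\mu_p$ to $\Omega$ has density $k(\beta)=\int_{\Omega\cap\{b=\beta\}}\vartheta_p$. Its integral is at least $m_{p,v}-2Td_p$. Between two consecutive cusp values, Stokes' formula and (\ref{short}) show that $k(\beta)$ varies by at most $\int_{\partial\Omega}|\vartheta_p|\pl T$. So $m_{p,v}-k(\beta)\pl T$ throughout one of the arcs.

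Inside this arc, choose a closed interval $I_0$ of length $\pg1$, with regular endpoints, avoiding $b(\partial\Omega)$ and the values of $b$ at the points of ${\rm div}M$ in $\Omega$. Then $\Omega_0=\Omega\cap b^{-1}(I_0)$ is a compact surface, and $b$ is constant on each boundary circle. We claim that $b$ has at most $2g+2J$ critical points in $\Omega_0$.

The function $b$ is nowhere locally constant, since $\mu_p$ is real analytic and non-zero. Near a critical point with value $\beta$, we have $b-\beta=(u_p-\beta\tau)/\tau$, with a harmonic numerator. So the point is isolated, and $\nabla b$ has index at most $-1$ there. By the Poincar\'e-Hopf formula, there are at most $-\chi(\Omega_0)$ critical points. This is at most $2g$ plus the number of discs among the components of $\Sb_v\setminus\Omega_0$. Such a disc must contain a cusp or a component of $\{\tau\leq T'\}$. Otherwise some $u_p-\beta\tau$ would be harmonic on it and zero on its boundary, making $b$ constant. The claim follows.

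Finally, choose $I_v\subset I_0$ of length $\pg1$ without critical values. The components of $\Omega\cap b^{-1}(I_v)$ are the required annuli. Shrinking the intervals, we may give them a common length $\eta$. \qed

\subsubsection*{The test functions}

Fix a smooth function $0\leq F\leq1$, supported in an interval of length $\eta/3$, with $\int F\gg\eta$, $|F'|\ll\eta^{-1}$ and $|F''|\ll\eta^{-2}$. At each place, translate it to the middle third of $I_v$. For $C\in{\cal C}_v$, let $\varphi_C$ be equal to $\tau F(b)$ on $C$, and to $0$ elsewhere.

Given any subfamily of the annuli, the sums of the corresponding $\varphi_C$ are the Green functions of an adelic divisor $\Phi$ with ${\rm div}\Phi=0$. It is integrable: by (\ref{flux}), adding a small multiple of it to $L_p$ preserves semipositivity. Put $k=\sum_v\sum_Ck_p(C)$, summed over the subfamily. Then (\ref{flux}) gives
\begin{equation}\label{Phi}
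\Phi\cdot L_p=k\int F\pg k,\qquad\|\Phi\|^2=-k\int FF''\pl k .
\end{equation}

\subsubsection*{Case $d>0$}

Take all the annuli. By (\ref{int}), (\ref{flux}) and Lemma \ref{inter}(i),
$$|\Phi\cdot M|\leq\sum_v\sum_C\int_C|\lambda_v|\,|F''(b)|\,d\mu_p\pl A .$$
By (\ref{CS}), $d\cdot(\Phi\cdot L)\leq|\Phi\cdot M|+\|\Phi\|\,\|M\|$. With Lemmas \ref{gap} and \ref{inter}, this reads $k\pl A+(kA)^{1/2}$, so $k\pl A$. Taking $T=T_0$ in Proposition \ref{annuli}, we get $m_p\pl1+A$, and (\ref{mass}) concludes.

\subsubsection*{Case $d=0$}

Here $d_q>0$, since $s$ is non-degenerate. Put $\gamma=(d_q/d_p)^{1/2}$, so that $1\pl\gamma\pl1$. For each annulus, (\ref{flux}) gives
$$2|k_q(C)|\int F=\Big|\int\varphi_C\,d\mu_P\Big|=\Big|\int\lambda_v\,dd^c\varphi_C\Big|\pl\int_C|\lambda_v|\,d\mu_p .$$
Hence $\sum_v\sum_C|k_q(C)|\pl A$. Let $\gamma_C=k_q(C)/k_p(C)$. The annuli with $|\gamma_C|>\gamma/2$ thus have total flux $\sum_v\sum_Ck_p(C)\pl A$. We define $\Phi$ and $k$ with the other annuli. By Proposition \ref{annuli},
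\begin{equation}\label{mp}
m_p\pl T+A+k .
\end{equation}

On such an annulus $C$, put $\psi=b_q-\gamma_Cb$. Its flux is zero, so the cross term disappears when we expand $\mu_q$:
\begin{equation}\label{split}
\int\varphi_C\,d\mu_q=\gamma_C^2\,k_p(C)\int F+{\cal E}_C,\qquad{\cal E}_C=\int_CF(b)\,\tau^2\,d\psi\wedge d^c\psi .
\end{equation}
At a finite place, $\psi$ is constant and ${\cal E}_C=0$. At an infinite place, we claim that, after enlarging $T_0$,
\begin{equation}\label{err}
\sum_C{\cal E}_C\pl(m_{p,v}+m_{q,v})/T .
\end{equation}

To prove this, put $\Gamma=|\nabla b_q|+\gamma|\nabla b|$, so that $|\nabla\psi|\leq\Gamma$. On the union of our annuli we have $\tau\geq T$, and therefore
$$\int\Gamma\,|\nabla b|\pl1/T,\qquad\int\tau^2\,\Gamma\,|\nabla b|\pl m_{p,v}+m_{q,v}.$$
By the coarea formula, there are $\beta_1$ in the first third of $I_v$ and $\beta_2$ in the last third such that, summing over these annuli,
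$$\int_{b=\beta_i}\Gamma\pl1/T,\qquad\int_{b=\beta_i}\tau^2\,\Gamma\pl m_{p,v}+m_{q,v}\qquad(i=1,2).$$
For $T_0$ large, the first integral is less than $1$. So $b_q$ has no monodromy around $C$, and $\psi$ is single valued. The form $\tau^2d^c\psi$ is closed. By Stokes' formula,
$${\cal E}_C\leq\int_{C\cap\{\beta_1\leq b\leq\beta_2\}}\tau^2\,d\psi\wedge d^c\psi\leq\sum_{i=1,2}\Big|\int_{C\cap\{b=\beta_i\}}\psi\,\tau^2\,d^c\psi\Big| .$$
As the flux of $\psi$ is zero, we may subtract from $\psi$ one of its values on each circle. Each term is then at most $\int\Gamma\cdot\int\tau^2\Gamma$, both integrals being taken on that circle. Summing over $C$ gives (\ref{err}).

Now (\ref{split}), (\ref{err}) and (\ref{mass}) give
$$\Phi\cdot L_q-\frac{\gamma^2}4\,k\int F\pl\frac HT,$$
whereas $d_q\,\Phi\cdot L=\gamma^2k\int F$ by (\ref{Phi}). By (\ref{CS}), the numbers $\Phi\cdot L_q$ and $d_q\,\Phi\cdot L$ differ by at most $\|\Phi\|\,\|L_q\|\pl(kA)^{1/2}$. Hence $k\pl A+H/T$. With (\ref{mass}) and (\ref{mp}), we obtain
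$$H\pl T+A+H/T ,$$
where the implied exponent does not depend on $T\geq T_0$. Taking for $T$ a large power of $D$ gives $H\pl1+A$. The Main Lemma is proved, and with it the Main Theorem.

\section{Appendix I: sections with many torsion values}

\subsection{Quadratic growth}

Let $E_0$ be an elliptic curve, and let $f$ be a function of degree $2$ on $E_0$ with simple zeros and $f(0)=1$. For $n\geq1$, let $S\subset\G_m\times E_0$ be the curve
$$\delta^{n^2}=f(np).$$
It is smooth, and irreducible because $f\circ[n]$ has simple zeros. The tautological section $(\delta,p)$ has $d_p=n^2$ and $d=2\deg\delta=4n^2$. So it is non-degenerate, with $D=2+5n^2$. Its finite set of torsion parameters contains $\mu_{n^2}\times E_0[n]$, which has $n^4=(D-2)^2/25$ elements. Hence $\kappa\geq2$.

\subsection{Linear growth above a fixed section}

Fix $G$ and $p$ with $d_p>0$, a rational lift $s_0$ of $p$, and a non-constant $t\in K$. Choose torsion parameters $y_0,\dots,y_n$ of $p$ at which $s_0$ is regular and $t$ takes distinct finite values. For $1\leq i\leq n$, there is $\alpha_i\in\G_m(\C)$ such that the translate of $s_0(y_i)$ by $\alpha_i$ is torsion.

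Let $f$ be a polynomial in $t$ of degree at most $n$, with $f(y_0)=0$ and $f(y_i)=\alpha_i$. The translate of $s_0$ by $f$ has toric degree $0<d=O(n)$. It is non-degenerate, and has at least $n$ torsion parameters. So only the logarithm could be removed from Theorem 1.

\section{Appendix II: application to Pell equations}

\begin{Corollary}
There is an absolute constant $\kappa'$ with the following property. Let $K$ be the function field of a complex curve. Let $Q\in K[X]$ be a monic separable quartic, and let $\varrho\in K$ satisfy $Q(\varrho)\neq0$. Suppose that $\varrho$ and the coefficients of $Q$ have degree at most $n$, with $n\geq2$. Consider the points $x$ of the curve at which these functions are finite and
$$U^2-(X-\varrho(x))^2\,Q_x(X)\,V^2=1$$
has a solution $U,V\in\C[X]$ with $V\neq0$. Their number is infinite or at most $n^{\kappa'}$.
\end{Corollary}
\noindent{\it Proof}: let $\cal U$ be the variety of triples $(\varrho,Q,\sqrt{Q(\varrho)})$ with $Q(\varrho)\,{\rm disc}(Q)\neq0$. Over $\cal U$, the generalized Jacobian attached to the node of $Y^2=(X-\varrho)^2Q(X)$ is an extension of an elliptic scheme by $\G_m$. The equation is solvable exactly where its section $(\infty_+)-(\infty_-)$ is torsion \cite[Appendix~II]{BMPZ}.

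After a fixed finite cover, $\cal U$ is a finite union of locally closed strata on which the coordinates of \S2.1 are regular functions. Our data define a rational map to one of these strata, from a cover of bounded degree of the curve. The pulled-back section therefore has degree $D\ll n$. Only $O(n)$ points of the curve fail to give a point of $\cal U$, and the Main Theorem applies to the others. \qed

\begin{thebibliography}{99}

\bibitem{BPR} M. Baker, S. Payne, J. Rabinoff, On the structure of non-archimedean analytic curves, Contemp. Math. 605 (2013).

\bibitem{BMPZ} D. Bertrand, D. Masser, A. Pillay, U. Zannier, Relative Manin-Mumford for semi-abelian surfaces, Proc. Edinburgh Math. Soc. 59 (2016), 837--875. Numbering refers to arXiv:1307.1008.

\bibitem{BS} F. Beukers, C. Smyth, Cyclotomic points on curves, in {\it Number theory for the millennium I}, A K Peters, 2002.

\bibitem{Bi} G. Binyamini, Point counting for foliations over number fields, Forum Math. Pi 10 (2022).

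\bibitem{CT} A. Chambert-Loir, A. Thuillier, Mesures de Mahler et \'equidistribution logarithmique, Ann. Inst. Fourier 59 (2009), 977--1014.

\bibitem{DKY} L. DeMarco, H. Krieger, H. Ye, Uniform Manin-Mumford for a family of genus 2 curves, Ann. of Math. 191 (2020).

\bibitem{DM1} L. DeMarco, N. M. Mavraki, Variation of canonical height and equidistribution, Amer. J. Math. 142 (2020).

\bibitem{DM2} L. DeMarco, N. M. Mavraki, Elliptic surfaces and intersections of adelic $\R$-divisors, J. Eur. Math. Soc. 26 (2024); arXiv:2012.14529.

\bibitem{FRL} C. Favre, J. Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, Math. Ann. 335 (2006).

\bibitem{GH} Z. Gao, P. Habegger, The relative Manin-Mumford conjecture, arXiv:2303.05045.

\bibitem{Gu} W. Gubler, The Bogomolov conjecture for totally degenerate abelian varieties, Invent. Math. 169 (2007).

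\bibitem{HLY} Z. Han, W. Luo, J. Yu, Uniform Mordell-Lang conjecture for semiabelian varieties, arXiv:2609.17233.

\bibitem{HS} M. Hindry, J. Silverman, The canonical height and integral points on elliptic curves, Invent. Math. 93 (1988).

\bibitem{JS} G. Jones (joint work with H. Schmidt), Effective relative Manin-Mumford for curves in families of multiplicative extensions of an elliptic curve, S\'eminaire de th\'eorie des nombres, Paris, 24 February 2020.

\bibitem{Le} B. Ya. Levin, {\it Lectures on entire functions}, Amer. Math. Soc., 1996.

\bibitem{LSW} N. Looper, J. Silverman, R. Wilms, A uniform quantitative Manin-Mumford theorem for curves over function fields, arXiv:2101.11593.

\bibitem{Ma} Yu. Manin, Rational points of algebraic curves over function fields, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).

\bibitem{Mo} A. Moriwaki, {\it Adelic divisors on arithmetic varieties}, Mem. Amer. Math. Soc. 242 (2016).

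\bibitem{ND} K.-H. Nguyen-Dang, Torsion, Betti rank, and small points in semiabelian schemes, arXiv:2609.14927.

\bibitem{Si} J. Silverman, {\it Advanced topics in the arithmetic of elliptic curves}, Springer, 1994.

\bibitem{Zh} S. Zhang, Small points and adelic metrics, J. Algebraic Geom. 4 (1995).

\end{thebibliography}

\end{document}
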